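# Phase transition for loop representations of spin-½ systems on high-dimensional lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the random loop model with weight $2^{\#\text{loops}}$ on $\mathbb Z^d$, which represents the spin-½ XXZ model with anisotropy $\Delta\in[-1,1]$. For large $d$ we locate the transition from finite to infinite loops at
$$\beta=\frac1d+\frac{4+\Delta+\Delta^2}{6d^2}+O(d^{-5/2}).$$
The spontaneous magnetisation vanishes below this window and is positive at every $\beta$ above it. This proves the formula that Björnberg and Ueltschi conjectured from a computation on trees. The result includes the Heisenberg ferromagnet and the easy-plane ferromagnets $0<\Delta<1$, where reflection positivity is not available.

## 1. Introduction

Random loop models turn correlations of quantum spins into connection probabilities. Every vertex of a graph carries a circle of length $\beta$, and neighbouring circles are joined at random times by links of two kinds, crosses and bars. Moving along the circles and changing circle at each link, one traces out a family of loops. Suppose that a fraction $u$ of the links are crosses and that configurations are weighted by $\theta^{\#\text{loops}}$. For $\theta=2$ one obtains the spin-½ XXZ model with $\Delta=2u-1$. This is due to Tóth [17] for the Heisenberg ferromagnet ($u=1$), to Aizenman and Nachtergaele [1] for the antiferromagnet ($u=0$), and to Ueltschi [18] in general. Magnetic order corresponds to infinite loops, and one wants to know at which $\beta$ they appear.

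On trees of large degree the threshold is known. After work of Angel [3] and Hammond [13] on $\theta=1$, Betz, Ehlert and Lees [4] found it to first order in the inverse degree for $\theta\ge1$, and also treated Galton–Watson trees. Björnberg and Ueltschi [6] found the second order on regular trees. Both papers use the tree as a substitute for a high-dimensional lattice. It is conjectured in [6] that the critical point of the XXZ model on $\mathbb Z^d$ is $\beta_*+o(d^{-2})$, where
$$\beta_*=\frac1d+\frac{1-\frac16(1-\Delta)(2+\Delta)}{d^2}=\frac1d+\frac{4+\Delta+\Delta^2}{6d^2}.\tag{1.1}$$

Much less is known on the lattice itself. For $u\le\frac12$, reflection positivity gives order at low temperature [11, 18]. For $\theta=u=1$ and $d\ge5$, Elboim and Sly [12] obtained infinite loops at large $\beta$. Spontaneous magnetisation of the Heisenberg ferromagnet in $d\ge3$ was proved only recently [15]. That proof works at very low temperature and uses that the loops are the cycles of a permutation. For $\theta=2$ and $\frac12<u<1$ we know of no earlier proof of order on $\mathbb Z^d$ in any dimension.

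Here we prove the conjecture for all $u\in[0,1]$. We add a small magnetic field and show that the magnetisation cannot drop below $(2d)^{-2}$ as the field is removed. The main step shows that a magnetisation of this size forces connection probabilities to decay, uniformly in the field. It combines a Bessel inequality for rewirings of the loops with a concentration bound of Lee–Yang type. Given the decay, a local computation determines the equation of state to second order.

From [15] we take the language of pins and the plan of a self-improving transience estimate in which stable polynomials control the unpinned loops. The stability that we use is a form of the Lee–Yang theorems of Suzuki and Fisher [16] and Dunlop [10], in the framework of [7]. The concentration bound is an inequality of Szász type, as in [14]. The local computation starts from a Ward identity in the spirit of [2], and its treatment of double links parallels [6].

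## 2. Definition and main result

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L$ even, and fix $\beta>0$, $u\in[0,1]$ and $h\ge0$. The *line* of a vertex $x$ is the circle $\{x\}\times\mathbb R/\beta\mathbb Z$. On each edge we place Poisson processes of crosses and bars, called *links*, with intensities $u$ and $1-u$. On each line we place a Poisson process of *pins* with intensity $2h$. All these processes are independent, and their points are called *marks*.

A loop moves along a line and jumps across each link that it meets. It keeps its direction in time at a cross and reverses it at a bar. A loop without pins is *free*. The other loops are cut at their pins into *strands*. Let $\mathbb P$ be the Poisson law reweighted by $2^{\#\text{free loops}}$. For $h=0$ this is the loop model with $\theta=2$.

Write $S$ for the union of the strands, $o=(0,0)$ and $m=\mathbb P(o\in S)$. The measure $\mathbb P$ represents the Gibbs state $\langle\cdot\rangle$ at inverse temperature $\beta$ of
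$$H=-\frac12\sum_{\{x,y\}}\big(\sigma^1_x\sigma^1_y+\Delta\,\sigma^2_x\sigma^2_y+\sigma^3_x\sigma^3_y\big)-h\sum_x\sigma^3_x,\qquad\Delta=2u-1,$$
where the $\sigma^i$ are Pauli matrices and the first sum runs over edges [18]. In particular $m=\langle\sigma^3_0\rangle$, which is nondecreasing in $h$. The spontaneous magnetisation is
$$m^*(\beta)=\lim_{h\downarrow0}\liminf_{L\to\infty}m .$$
By convexity of the pressure, $\limsup$ gives the same value. A fixed ball contains a pin with probability $O(h)$, so for every $r$
$$\liminf_{h\downarrow0}\liminf_{L\to\infty}\mathbb P(\text{the loop through $o$ reaches distance }r)\ge m^*(\beta).$$
Thus $m^*>0$ gives infinite loops in the limit. Finally, let $\beta\ell_L(\beta)$ be the expected length of the loop through $o$ at $h=0$.

**Theorem 1.** *There are constants $C_0$ and $d_0$ such that the following holds for all $d\ge d_0$ and $u\in[0,1]$, with $\beta_*$ as in (1.1).*

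1. *If $\beta\ge\beta_*+C_0d^{-5/2}$, then $m^*(\beta)\ge(2d)^{-2}$, and $\ell_L(\beta)\to\infty$ as $L\to\infty$.*
2. *If $\beta\le\beta_*-C_0d^{-5/2}$, then $m^*(\beta)=0$ and $\limsup_{L\to\infty}\ell_L(\beta)\le d^{3/2}$.*

Part 1 has no upper restriction on $\beta$. As in [15], order is understood as spontaneous magnetisation. We do not show that loops at $h=0$ fill a positive fraction of the torus, nor that there is only one transition inside the window.

We also identify the magnetisation in the limit of high dimension. Let $\mu(\lambda)$ be the largest solution of $\mu=\tanh(\lambda\mu)$.

**Theorem 2.** *As $d\to\infty$, we have $m^*(\beta)-\mu(\beta d)\to0$, uniformly in $\beta>0$ and $u\in[0,1]$.*

The tree does not predict the lattice threshold for every $\theta$. For the spin-1 model with $\theta=3$, the formula of [6] predicts $\beta_c\sim3/(2d)$. The mean-field mechanism of Biskup and Chayes [5] produces order earlier.

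**Proposition 3.** *Take the weight $3^{\#\mathrm{loops}}$, $h=0$ and $u\le\frac12$, and let $\kappa(x)$ be the probability that $o$ and $(x,0)$ share a loop. If $d$ is large and $\beta\ge1.4/d$, then $\liminf_{L\to\infty}|\Lambda|^{-1}\sum_x\kappa(x)>0$.*

## 3. Proofs

We begin with three preparatory lemmas. The decay estimate is Proposition 7 and the equation of state is Proposition 10. The theorems follow from these by continuity arguments.

Throughout, $d$ is large, $L\ge4d^2$, and $c,C$ denote positive absolute constants. We put
$$q=2d,\qquad\lambda=\beta d,$$
and $e$ is a unit vector. The law of simple random walk after $n$ steps is $D_n$, and $\hat D(k)=\frac1d\sum_i\cos k_i$.

Strands and free loops are called *components*. We write $z\sim z'$ if the two points lie on the same component. We write $z\approx z'$, and call the points *equivalent*, if $z\sim z'$ or both lie in $S$. The event that three points lie on one strand with $y$ in the middle is $[z\,y\,z']$.

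Colour the strands red, and colour each free loop red or blue by a fair coin. The coloured configuration has constant density with respect to the Poisson law times counting measure on the allowed colourings. In the expansion of $e^{-\beta H}$ the colours are the values $\pm1$ of $\sigma^3$, and an inserted $\sigma^1$ flips the colour. Hence the time-ordered correlations satisfy
$$\tau(z,z'):=\mathbb P(z\sim z')=\langle\sigma^1_z\sigma^1_{z'}\rangle,\qquad G(z,z'):=\mathbb P(z\approx z')=\langle\sigma^3_z\sigma^3_{z'}\rangle,\tag{3.1}$$
$$\langle\sigma^3_y\sigma^3_z\sigma^3_{z'}\rangle\ge\mathbb P(y\in S,\,z\approx z'),\qquad\langle\sigma^3_y\sigma^1_z\sigma^1_{z'}\rangle=\mathbb P(y\in S,\,z\sim z')-2\,\mathbb P([z\,y\,z']).\tag{3.2}$$
We abbreviate $\tau(x,t)=\tau(o,(x,t))$ and $\tau(x)=\tau(x,0)$. A hat denotes the spatial Fourier transform, and $\chi(k)=\int_0^\beta\hat\tau(k,t)\,dt$.

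**Lemma 4.** *Let $h>0$, and put $J(t)=\langle\sigma^1_o(\sigma^1_z\sigma^3_y-\sigma^3_z\sigma^1_y)\rangle$ with $z=(0,t)$ and $y=(e,t)$. Then*
$$m=\frac\lambda\beta\int_0^\beta J(t)\,dt+h\int_0^\beta\tau(0,t)\,dt,\qquad\chi(0)=\frac mh.\tag{3.3}$$
*Moreover, for $0<t\le\beta$,*
$$0\le\hat\tau(k,t)\le\hat\tau(k)\le\chi(k)/t+C(q+h)t.\tag{3.4}$$

*Proof.* With $Z=\operatorname{Tr}e^{-\beta H}$ we have
$$\langle[A,B]\rangle=Z^{-1}\int_0^\beta\operatorname{Tr}\big(e^{-(\beta-t)H}[H,B]e^{-tH}A\big)\,dt.$$
Taking $A=\sigma_0^1$, with $B=\sigma^2_0$ and then $B=\sum_x\sigma^2_x$, gives (3.3).

By the spectral theorem, $t\mapsto\hat\tau(k,t)$ is nonnegative and convex. It is symmetric about $\beta/2$. Its derivative at $0$ is $-\frac12\langle[A^*,[H,A]]\rangle$ with $A=|\Lambda|^{-1/2}\sum_xe^{ikx}\sigma^1_x$, which is $O(q+h)$. This gives (3.4). ∎

For $b:\Lambda\to[0,\infty)$ put
$$|b|=\sum_xb(x),\qquad X_b=\sum_xb(x)\sigma^3_x,\qquad V(b)=\sum_{x,y}b(x)b(y)\tau(x-y).$$

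**Lemma 5.** *For all space-time points, all $b\ge0$ and all real $s$,*
$$G(z_1,z_2)\le\tau(z_1,z_2)+m^2,\tag{3.5}$$
$$\mathbb P(z_1\in S,\ z_2\approx z_3)\le16\,m\max_{i\ne j}G(z_i,z_j),\tag{3.6}$$
$$\langle e^{sX_b}\rangle\le\exp\big(sm|b|+2s^2V(b)\big).\tag{3.7}$$

*Proof.* A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. We use three standard facts.

- The class of stable polynomials together with $0$ is closed under products, limits, substitution of real values, and the operators $\partial_x+\partial_y$ [7, 9].
- A quadratic form with nonnegative coefficients and exactly one positive eigenvalue is stable [9].
- A real stable multi-affine polynomial $P$ satisfies $\partial_1P\,\partial_2P\ge P\,\partial_1\partial_2P$ at all real points [8].

Choose an eigenbasis $|0\rangle,|1\rangle$ of $\sigma^2$ in which $\sigma^3=\sigma^++\sigma^-$, where $\sigma^+=|0\rangle\langle1|$ and $\sigma^-=|1\rangle\langle0|$. Then $\sigma^1=\pm i(\sigma^+-\sigma^-)$, and $e^{-tH}$ has nonnegative entries. Give a matrix $A$ the symbol $\sum A_{\alpha\alpha'}x^\alpha y^{1-\alpha'}$, with one pair of variables for each site. Products and traces of matrices are obtained by applying operators $\partial_x+\partial_y$ and setting $x=y=0$, so they preserve stability.

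Up to a constant, an edge contributes $uT+(1-u)Q$ to $-H$, where $T$ is the transposition and $Q=\frac12(1+\sigma^1\sigma^1-\sigma^2\sigma^2+\sigma^3\sigma^3)$. For $\varepsilon\ge0$ the symbol of $1+\varepsilon(uT+(1-u)Q)$ is
$$(x_1+y_1)(x_2+y_2)+\varepsilon u(x_1+y_2)(x_2+y_1)+\varepsilon(1-u)(x_1+x_2)(y_1+y_2).$$
Each of the three products equals $\frac14(x_1+x_2+y_1+y_2)^2$ minus a square, so this symbol is stable. The symbols of $1+a\sigma^+$ and $1-a\sigma^-$ are $x+y+a$ and $-xy(a-1/x-1/y)$, and both are stable in $(x,y,a)$. Real values of $a$ account for the field. By Trotter's formula, for all signs $\epsilon_i$ the polynomial
$$(a_i)\mapsto\Big\langle\prod_i\big(1+\epsilon_ia_i\sigma^{\epsilon_i}_{z_i}\big)\Big\rangle$$
is real and stable.

Let $c_{ij},c_{123}\ge0$ be the moments of the $\sigma^{\epsilon_i}_{z_i}$, and note that $\langle\sigma^\pm\rangle=m/2$. If $\epsilon_1=\epsilon_2$, the third fact gives, for $s\ge0$,
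$$\big(\tfrac m2+sc_{13}\big)\big(\tfrac m2+sc_{23}\big)\ge\big(1+\tfrac{sm}2\big)(c_{12}+sc_{123}).\tag{3.8}$$
At $s=0$ this yields (3.5), because $G-\tau=2\langle\sigma^+\sigma^+\rangle+2\langle\sigma^-\sigma^-\rangle$. Next, each $c_{ij}$ is at most $\bar G=\max_{i\neq j}G(z_i,z_j)$. Taking $s=m/(2\bar G)$ gives $c_{123}\le2m\bar G$. Among three signs two always agree, so summing over the eight choices and using (3.2) proves (3.6).

For (3.7), observe that $\langle\exp\sum_xb(x)(a_1\sigma^+_x-a_2\sigma^-_x)\rangle$ is likewise a locally uniform limit of real stable polynomials. It therefore suffices to show that every real stable $P(a_1,a_2)$ with $P(0)=1$ satisfies
$$\log|P(s,-s)|\le s(\partial_1-\partial_2)P(0)+2s^2V,\qquad V:=-(\partial_1+\partial_2)^2\log P(0).$$
In the limit, $(\partial_1-\partial_2)P(0)=m|b|$ and $V=V(b)$.

The functions $g_j=-\partial_jP/P$ have nonnegative imaginary part on the product of the half-planes. Put $v_j=(\partial_1+\partial_2)g_j(0)\ge0$, so that $v_1+v_2=V$. The Schwarz–Pick lemma gives
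$$|g_j(a)-g_j(a')|^2\le\operatorname{Im}g_j(a)\,\operatorname{Im}g_j(a')\,\max_k\frac{|a_k-a_k'|^2}{\operatorname{Im}a_k\operatorname{Im}a_k'}.$$
By symmetry assume $s>0$. Take $a=r(1+i,-1+i)$ and $a'=(i\varepsilon,i\varepsilon)$, and let $\varepsilon\downarrow0$. Since $g_j(0)$ is real, we obtain $|g_j(a)-g_j(0)|\le2rv_j$. Integration over $r\in[0,s]$ gives
$$\log|P(s+is,-s+is)|\le s(\partial_1-\partial_2)P(0)+\sqrt2\,s^2V.$$
The left side is at least $\log|P(s,-s)|$, because $\zeta\mapsto P(s+\zeta,-s+\zeta)$ has only real zeros. ∎

All the decay that we need is contained in the following weak condition:
$$\sum_{x\in\Lambda}\tau(x)^4\le e^{\sqrt d}.\tag{H}$$

**Lemma 6.** *Under* (H) *we have $\tau(e)\le d^{-1/24}$, and $V(D_n)\le(nd)^{-10}$ for $200\le n<L/2$.*

*Proof.* Put $V_n=V(D_n)=\sum_x\tau(x)D_{2n}(x)$. Hölder's inequality gives $V_n^4\le e^{\sqrt d}D_{2n}(0)$. Pairing opposite steps shows that $D_{2n}(0)\le(n/d)^n$. The inequality $1-\hat D(k)\ge2|k|^2/(\pi^2d)$ shows that $D_{2n}(0)\le(d/n)^{d/2}$.

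The first bound gives $V_n\le d^{-n/12}$ for $n=\lceil\sqrt d\,\rceil$. Now $V_n$ is the $n$-th moment of $\hat D^2$ under the probability weights $\hat\tau(k)/|\Lambda|$. By Jensen's inequality the same estimate holds for all smaller $n$, and $\tau(e)\le V_1^{1/2}$. Since $V_n$ is nonincreasing, the claim follows for $n\le d^2$. For $n\ge d^2$ the second bound gives $V_n^4\le e^{\sqrt d}n^{-d/4}$, which suffices. ∎

### 3.1 Decay of connection probabilities

**Proposition 7.** *Let $\beta\ge1/q$ and $0<h_0\le q$. If $L$ is large enough, depending on $d,u,\beta,h_0$, then* (H) *holds at $h=q$ and at every $h\in[h_0,q]$ for which $m\ge q^{-2}$.*

We will bound the Dirichlet energy of a function that dominates a multiple of $\tau$. The source of the bound is the following lemma.

Consider finitely many wires whose ends are either *terminals* or are attached to *switches*. Switch $i$ sits at two points $z_i,z_i'$ and has four legs. In state $\eta_i=0$ the wires pass straight through these points, and in state $\eta_i=1$ the points are joined by a cross. The $\eta_i$ are independent Bernoulli variables with parameter $p\in(0,1)$. The wires then form closed loops and strands joining two terminals.

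Distinguish two terminals, and let $g(z)$ be the number of distinguished ends of the strand through $z$. Put $\Gamma(z,z')=g(z)-g(z')$ if both points lie on strands, and $\Gamma(z,z')=0$ otherwise.

**Lemma 8.** *We have $p(1-p)\sum_i\mathbb E[\Gamma(z_i,z_i')\mid\eta_i=0]^2\le2$.*

*Proof.* For a terminal $\alpha$, let $F_\alpha$ be the indicator that the other end of its strand is distinguished. Then $\sum_\alpha F_\alpha=2$.

Follow the strand from $\alpha$, reading the state of each switch on first arrival. Put $\epsilon_{\alpha i}=1$ if switch $i$ is first reached at $z_i$, $\epsilon_{\alpha i}=-1$ if it is first reached at $z_i'$, and $\epsilon_{\alpha i}=0$ if it is never reached. This variable does not depend on $\eta_i$.

The variables $\epsilon_{\alpha i}(\eta_i-p)$ are orthogonal in $i$. Indeed, on the event that $i$ is reached before $j$, one may average over $\eta_j$ last. Write $\partial_iF$ for the change of $F$ when $\eta_i$ goes from $0$ to $1$. Bessel's inequality gives
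$$p(1-p)\sum_i\frac{\mathbb E[\epsilon_{\alpha i}\,\partial_iF_\alpha]^2}{\mathbb P(\epsilon_{\alpha i}\ne0)}\le\mathbb EF_\alpha,$$
where terms with zero denominator are omitted. When switch $i$ is removed, each of its legs leads to at most one terminal, so $\sum_\alpha\mathbb P(\epsilon_{\alpha i}\ne0)\le4$. Summing over $\alpha$ and using Cauchy–Schwarz,
$$p(1-p)\sum_i\mathbb E\Big[\sum_\alpha\epsilon_{\alpha i}\,\partial_iF_\alpha\Big]^2\le8.$$

It remains to check that the inner sum is $-2\Gamma(z_i,z_i')$, evaluated at $\eta_i=0$. Suppose that $z_i$ and $z_i'$ lie on different strands. The switch then exchanges partners between the two pairs of terminals. The two terminals of the strand through $z_i$ together contribute $g(z_i')-g(z_i)$, and so do the other two. In every other case the switch does not alter the pairing of terminals, and both sides vanish. ∎

We return to the loop model. Let $\mathbb P^o$ be the coloured measure conditioned on $o$ being red. We regard it as the model with one extra pin at $o$, and under $\mathbb P^o$ the set $S$ includes the strands ending there. We have $\mathbb P^o\le2\mathbb P$, and on uncoloured configurations also $\mathbb P^o\ge\frac12\mathbb P$.

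Every pin provides two terminals. We distinguish the two at $o$ and define $g$ and $\Gamma$ as above, with $g=0$ off $S$. In the rest of this subsection a vertex $x$ is identified with the point $(x,0+)$. Then
$$\tfrac12\tau(x)\le\mathbb E^og(x)\le4\tau(x).\tag{3.9}$$
A *blue observable* is a function of the set of blue vertices and of its partition into loops.

**Lemma 9.** *Let $u\ge\frac12$, $\beta\ge1/q$, $h\le q$ and $1\le|a|_1\le n<L/2$. If $W_x$, $x\in\Lambda$, are blue observables with $\mathbb E^oW_x^4\le1$, then*
$$\Big(\sum_x\mathbb E^o\big[W_x\,\Gamma(x,x+a)\big]^2\Big)^{1/2}\le(nq)^{Cn}.$$

*Proof.* Fix a shortest path $\gamma$ from $0$ to $a$, with edges $e_1,\dots,e_l$. Crosses placed in order on $e_1,\dots,e_{l-1},e_l,e_{l-1},\dots,e_1$ exchange the wires at the two ends of $\gamma$ and return all other wires to their places. Let $\pi_x$ be this sequence of $2l-1$ crosses, translated by $x$. We will use it as a switch.

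Put $\delta=q^{-20}$ and $I=(0,\delta]$. Let $A_x(Y,k)$ be the event that $x+Y$ is the set of vertices connected to $x+\gamma$ by links in $I$, and that $(x+Y)\times I$ contains exactly $k$ marks. For each $x$ these events form a partition. The set $Y$ is connected, contains $\gamma$, and has $|Y|\le n+k+1$. Given $k$, there are at most $q^{2(n+k+1)}$ such sets. Adding a mark multiplies the weight by at most $2$, so Mecke's formula gives
$$\mathbb P^o(A_x(Y,k))\le2\,\frac{(6q\delta|Y|)^k}{k!}\le2e^{n+1}q^{-16k}.\tag{3.10}$$

Fix $Y$ and $k$. Split $\Lambda$ into at most $|Y|^2$ classes, in each of which the sets $x+Y$ are disjoint, and consider one class. The *word* at $x$ is the list of marks in $(x+Y)\times I$ in chronological order, with their times forgotten. A word is *admissible* if it has length $k$ and its links connect every vertex of $x+Y$ to $x+\gamma$. Call $x$ *active* if

- no link in $I$ leaves $x+Y$;
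- the vertices $x$ and $x+a$ are red;
- the word at $x$ is $w_x$ or $\pi_xw_x$ for an admissible word $w_x$.

Put $\eta_x=0$ in the first case and $\eta_x=1$ in the second. The cases are disjoint, since the lengths differ.

Let $\mathcal G$ record the set of active $x$, their words $w_x$ with the colours of the wires in them, and the coloured configuration outside the active boxes. Prefixing $\pi_x$ only exchanges two red wires, so it is a bijection on colourings. The coloured measure has constant density. Hence, given $\mathcal G$, the $\eta_x$ are independent Bernoulli variables with
$$\frac p{1-p}=\frac{(u\delta)^{2l-1}\,k!}{(k+2l-1)!},\qquad\text{so that}\qquad\frac1p\le2\Big(\frac{2(k+2n)}\delta\Big)^{2n}.$$
The $\eta_x$ do not affect which blue vertices share a loop, so all $W_x$ are $\mathcal G$-measurable. The red wires form a system to which Lemma 8 applies.

Put $\bar\Gamma_x=\mathbb E^o[\Gamma(x,x+a)\mid\mathcal G,\eta_x=0]$ for active $x$, and $\bar\Gamma_x=0$ otherwise. Since $\Gamma$ vanishes unless both points are red, Cauchy–Schwarz gives
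$$\mathbb E^o[W_x\Gamma(x,x+a);A_x]^2=\mathbb E^o[(1-p)W_x\bar\Gamma_x]^2\le\mathbb E^o[W_x^2;A_x]\;\mathbb E^o[(1-p)\bar\Gamma_x^2].$$
The first factor is at most $\mathbb P^o(A_x)^{1/2}$. By Lemma 8 the second factors sum to at most $2/p$ over the class.

Sum over the classes, use (3.10), and apply Minkowski's inequality to the sum over $Y$ and $k$. The left side of the lemma is then at most
$$C\sum_{k\ge0}q^{2(n+k+1)}(n+k+1)\big(2q^{20}(k+2n)\big)^ne^nq^{-4k}\le(nq)^{Cn}.\qquad∎$$

*Proof of Proposition 7.* By (3.3) and (3.4) with $t=1/q$,
$$\sum_x\tau(x)\le q/h+C.\tag{3.11}$$
In particular (H) holds at $h=q$.

For $u\le\frac12$ the Hamiltonian is reflection positive, since the field term is real and reflection symmetric. Gaussian domination [11, 18] gives $\chi(k)\le C/(q(1-\hat D(k)))$ for $k\ne0$. By (3.4),
$$\hat\tau(k)\le C/(1-\hat D(k)),\qquad k\ne0.\tag{3.12}$$
The mean of $(1-\hat D)^{-2}$ over $[-\pi,\pi]^d$ is bounded uniformly in $d\ge5$. Parseval's identity and (3.11) now give $\sum_x\tau(x)^2\le C$ for large $L$, and (H) follows.

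Let $u\ge\frac12$. We show that, for $h\in[h_0,q]$ and large $L$,
$$\text{(H) and }m\ge q^{-2}\quad\Longrightarrow\quad\sum_x\tau(x)^4\le q^C.\tag{3.13}$$
This suffices. Indeed, $q^C<e^{\sqrt d}$, the sum is continuous in $h$, and $m$ is monotone, so (H) persists as $h$ decreases from $q$ for as long as $m\ge q^{-2}$.

*Step 1: a search for strands.* Lemma 9 compares values of $g$ only at points of $S$. We therefore let each vertex $v$ sample points farther and farther away until it finds one in $S$. Put
$$n(s)=200+\big\lfloor(s/q^3)^{1/2}\big\rfloor,\qquad\rho^v_s=D_{n(s)}(\cdot-v),\qquad b^v_s=\int_0^s\rho^v_r\,dr,$$
for $0\le s\le R:=(\log L)^2$. With $N(b)=\sum_{x\in S}b(x)$, define
$$\bar g_v=\int_0^Re^{-N(b_s^v)}\sum_x\rho^v_s(x)g(x)\,ds,\qquad r_v=e^{-N(b^v_R)},\qquad\varphi(v)=\mathbb E^o\bar g_v.$$
Replacing $g$ by $\mathbf 1_S$ in the integral gives $1-r_v$. Hence $0\le\bar g_v\le2$, and
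$$\bar g_v(1-r_{v'})-\bar g_{v'}(1-r_v)=\int_0^R\!\!\int_0^Re^{-N(b^v_s+b^{v'}_{s'})}\sum_{x,x'}\rho^v_s(x)\rho^{v'}_{s'}(x')\,\Gamma(x,x')\,ds\,ds'.\tag{3.14}$$

*Step 2: replacing the weight by a blue observable.* For a loop $\omega$ let $b(\omega)=\sum_{x\in\omega}b(x)$, and put
$$W_b=e^{-|b|}\prod_{\omega\text{ blue}}\big(2e^{b(\omega)}-1\big).$$
The average of $W_b$ over the colours of the free loops is $e^{-N(b)}$. Since $\Gamma$ does not depend on the colours, we may replace $e^{-N(b)}$ by $W_b$ in the expectation of (3.14).

From $2e^t-1\le e^{2t}$ we get $0\le W_b\le e^{-X_b}$, where $X_b$ is evaluated on the colours. So (3.7) gives
$$\mathbb E^oW_b^4\le2\exp\big(-4m|b|+32V(b)\big).$$
The quadratic form $V$ is positive semidefinite. By Cauchy–Schwarz and Lemma 6,
$$V(b^v_s)\le s\int_0^sV(D_{n(r)})\,dr\le s\sum_{j\ge0}\frac{q^3(2j+1)}{((200+j)d)^{10}}\le\frac s{64q^2}.$$
For $b=b^v_s+b^{v'}_{s'}$ we thus have $32V(b)\le(s+s')/q^2$. Since $m\ge q^{-2}$,
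$$(\mathbb E^oW_b^4)^{1/4}\le2e^{-(s+s')/(2q^2)}.\tag{3.15}$$
In particular $\mathbb E^or_v\le2e^{-R/(2q^2)}$, which decays faster than any power of $L$.

*Step 3: the energy of $\varphi$.* Take expectations in (3.14) with $v'=v+e$. For fixed $s$, $s'$ and fixed offsets $x-v$, $x'-v'$, apply Lemma 9 with $n=n(s)+n(s')+1$. Terms with $x=x'$ vanish. Minkowski's inequality and (3.15) give, as $L\to\infty$,
$$\|\varphi-\varphi(\cdot+e)\|_2\le o(1)+2q^6\sum_{j,j'\ge0}(2j+1)(2j'+1)\,e^{-q(j^2+j'^2)/2}\big((401+j+j')q\big)^{C(401+j+j')}.$$
The right side is at most $q^C$, with a larger absolute constant.

On the four-dimensional torus of side $L$ we have the Sobolev inequality
$$\|\varphi\|_4^2\le C\big(\|\nabla\varphi\|_2^2+L^{-2}\|\varphi\|_2^2\big).$$
Squaring it and summing over four-dimensional slices extends it to $\Lambda$. By (3.9) and (3.11), $\|\varphi\|_2^2\le2\|\varphi\|_1\le8R(q/h_0+C)=o(L^2)$. Therefore $\|\varphi\|_4\le q^C$.

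Finally, the part $s\le1$ of the integral defining $\bar g_v$ gives
$$\varphi(v)\ge c\,D_{200}(0)\,\tau(v)\ge c\,q^{-200}\tau(v).$$
This proves (3.13). ∎

### 3.2 The equation of state

Define
$$f(\lambda)=1-\lambda+\frac1q\Big[\lambda^2\Big(1+\frac\Delta3\Big)+\lambda^3\,\frac{1+\Delta^2}3\Big].$$
Then $f'\le-\frac12$ on $[0,2]$, and $f(\beta_*d)=O(q^{-2})$.

**Proposition 10.** *Suppose that $\lambda\le2$, $0<\beta h\le4$, $m\le q^{-2}$ and* (H) *hold. Then*
$$c\beta h-Cmq^{-3/2}\le m\,f(\lambda)\le2\beta h+Cmq^{-3/2}.$$

*Proof. Step 1: removing vertices.* Let $U$ be a set of at most four vertices, and let $\mathbb P_U$ be $\mathbb P$ conditioned on no mark touching $U$. The marks touching $U$ have bounded total intensity, and each changes the weight by a factor in $[\frac12,2]$. Hence $\mathbb P_U\le C\mathbb P$. If $K$ is the number of these marks, the density of $\mathbb P$ with respect to the product of $\mathbb P_U$ and their Poisson law lies between $c2^{-K}$ and $C2^K$. Taking $U=\{0\}$, with no mark or a single pin, we find
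$$\tau(0,t)\ge c,\qquad m\ge c\beta h.\tag{3.16}$$

The outer endpoints of the links that leave $U$ are called *ports*. Statements that ports lie in $S$, or are equivalent, always refer to the configuration with the marks touching $U$ deleted. Under the Poisson law the ports are independent, each uniform in time and over at least $q-3$ neighbours of a vertex of $U$. So, up to a constant, the probability that some two or three ports have a given property is bounded by the $\mathbb P$-probability for independent points of this kind. Requiring a pin on $U$ as well costs a factor $C\beta h$. Requiring a link inside $U$ costs a factor $C/q$.

*Step 2: rough bounds.* Let $\bar\tau(x)$ be the time average of $\tau(x,t)$. If $x\ne0$ and $o\sim(x,t)$, then $o$ lies on the same component as a port of $\{x\}$. Thus $\tau(x,t)\le C(D_1*\bar\tau)(x)$. Iterating this 400 times,
$$\tau(x,t)\le C\sum_{n\le400}D_n(x)+C(D_{400}*\bar\tau)(x).$$
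The last convolution is at most $V(D_{200})\le d^{-10}$, by (3.4) and Lemma 6. With (3.5) we obtain
$$G(o,(x,t))\le Cq^{-\min(|x|_1,2)}.\tag{3.17}$$

Now let $z_0,z_1$ be any points, possibly equal, and let $w,w'$ be independent random points with the law of a port. By Cauchy–Schwarz, (3.6) and (3.17),
$$\mathbb P(z_0\in S,\ z_1\approx w)\le\big(m\,\mathbb P(z_0\in S,\ w\approx w')\big)^{1/2}\le Cmq^{-1/2}.\tag{3.18}$$

*Step 3: the quantity to be computed.* For the rest of this proof let $o=(0,t')$, $z=(0,t)$ and $y=(e,t)$, with $t,t'$ independent and uniform. By (3.2) and invariance under time shifts, the time average of $m-J$ equals $\mathbb E\psi$, where
$$\psi=\mathbf 1\{y\in S,\ o\not\sim z\}+\mathbf 1\{z\in S,\ o\sim y\not\sim z\}+\mathbf 1[z\,o\,y]-\mathbf 1[o\,z\,y]+3\cdot\mathbf 1[o\,y\,z].$$
Let $\Psi$ be the average of $\psi$ over $t,t'$. It vanishes in each of the following situations:

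- neither of the lines $0$ and $e$ meets $S$;
- the line $0$ lies within one component, which avoids the line $e$;
- the line $e$ lies within one free loop, which avoids the line $0$.

We claim that
$$\mathbb E\Psi=\frac mq\Big[\lambda\Big(1+\frac\Delta3\Big)+\lambda^2\,\frac{1+\Delta^2}3\Big]+O\big(mq^{-3/2}+\beta h/q\big).\tag{3.19}$$
Together with (3.3) and (3.16), this proves the proposition.

A *defect* is a link on $\{0,e\}$, or a pair of links on one and the same other edge touching $0$ or $e$. Let $F$ be the number of defects.

*Step 4: no defect.* Take $U=\{0,e\}$. If $F=0$, the ports lie on distinct vertices.

If $U$ carries a pin, then $\Psi\ne0$ requires a second pin, a port in $S$, or two equivalent ports. By (3.16) and (3.17) this has probability $O(\beta h/q)$.

Suppose that $U$ carries no pin. Two ports lie on adjacent vertices with probability $O(1/q)$. So, by (3.6) and (3.17), the probability that one port is in $S$ and two others are equivalent is $O(mq^{-2})$. Outside this event, $\Psi\ne0$ requires that each of the two lines has exactly one port in $S$, and that all other ports lie on distinct free loops.

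In that situation the line $0$, together with the free loops attached to it, forms an interval of a strand, and this interval avoids the line $e$. Hence $\psi=\mathbf 1[z\,o\,y]-\mathbf 1[o\,z\,y]$. This expression does not depend on the position of $y$ on its line, and it changes sign when $o$ and $z$ are exchanged. So $\Psi=0$ here as well, and
$$\mathbb E[\Psi;F=0]=O(mq^{-2}+\beta h/q).$$

*Step 5: defects.* Pairs of defects have total intensity $O(q^{-2})$. If $\Psi\neq0$, then after deleting the links of such a pair, one of the at most four lines involved still meets $S$. By Step 1 this has probability $O(m)$. Mecke's formula therefore gives
$$\mathbb E[\Psi;F\ge1]=\mathbb E[F\Psi]+O(mq^{-2}).$$
By the same formula, $\mathbb E[F\Psi]$ is obtained by adding one defect to a sample of $\mathbb P$, multiplying $\Psi$ by the resulting change of weight, and integrating over the defect. The total intensity of defects is $O(1/q)$.

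Fix the edge of the defect, and let $U$ consist of its endpoints together with $0$ and $e$. Call a configuration *plain* if it has no pin on $U$, no link inside $U$, and no two equivalent ports. By Step 1 and (3.18),
$$\mathbb P(\text{not plain, and a line of $U$ meets }S)\le C(mq^{-1/2}+\beta h).$$
So we may restrict to plain configurations, within the error allowed in (3.19).

In a plain configuration each line of $U$ lies within one component, which runs once around the line in a fixed direction, with excursions along free loops. These components are distinct, and at most one is a strand. For each line of $U$, the probability that the configuration is plain and that this line is in $S$ equals $m+O(mq^{-1/2}+\beta h)$. There are three kinds of defect.

(a) *A link on $\{0,e\}$.* Its intensity is $\beta$, and it multiplies the weight by $\frac12$.

If the line $0$ was in $S$, the line $e$ is inserted into it at a uniform time. Then $o,z,y$ lie on the strand in uniformly random order, and $\psi$ has mean $\frac13(1-1+3)=1$.

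If the line $e$ was in $S$, then $y$ is never in the middle. Measure time in units of $\beta$, starting where the strand enters the line $e$ and following its direction. Let $s$ be the time of the link. Then $[z\,o\,y]$ has conditional probability $1-|s-t|$ for a cross and $|s-t|$ for a bar. Since $\mathbb E|s-t|=\frac13$, the mean of $\psi$ is $\frac13$ for a cross and $-\frac13$ for a bar.

The contribution of (a) is therefore $\frac\beta2\,m\,(1+\frac\Delta3)$.

(b) *Two links on an edge $\{0,v\}$ with $v\neq e$.* The intensity is $(q-1)\beta^2/2$. Only the case where the line $e$ is in $S$ contributes, and then $\psi=\mathbf 1\{o\not\sim z\}$. Two links of different type merge the free loops of $0$ and $v$, so that $\psi=0$. Two links of the same type leave the weight unchanged and put the two arcs of the line $0$ on different loops. They separate $o$ from $z$ with probability $\frac13$. The types agree with probability $\frac12(1+\Delta^2)$, so the contribution is $(q-1)\frac{\beta^2}2\,m\,\frac{1+\Delta^2}6$.

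(c) *Two links on an edge $\{e,v\}$ with $v\ne0$.* The component of the line $0$ is unaffected, and $\psi=0$.

Since $\beta=2\lambda/q$, these contributions add up to (3.19). ∎

### 3.3 Occurrence of long loops

Away from the critical window we use the Gibbs variational principle in place of Proposition 10. Let $\mathsf s(x)$ be the entropy of a $\pm1$ variable with mean $x$, and put
$$\Phi(x)=\frac{x^2}2+\frac{\beta hx+\mathsf s(x)}\lambda.$$

**Lemma 11.** *Under* (H) *we have $\Phi(m)\ge\max_{[0,1]}\Phi-\frac32d^{-1/24}$.*

*Proof.* Product trial states give $|\Lambda|^{-1}\log Z\ge\lambda\max\Phi$. By subadditivity, the entropy per site of the Gibbs state is at most $\mathsf s(m)$. In the eigenbasis of $\sigma^3$ the matrix $e^{-\beta H}$ has nonnegative entries, so $|\langle\sigma^2_0\sigma^2_e\rangle|\le\tau(e)$. With (3.5) this gives
$$|\Lambda|^{-1}\log Z\le\tfrac\lambda2\big(m^2+3\tau(e)\big)+\beta hm+\mathsf s(m).$$
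Now apply Lemma 6. ∎

*Proof of Theorem 1, part 1.* Fix $h_0\in(0,q]$ and take $L$ as in Proposition 7. We show that $m>q^{-2}$ for all $h\in[h_0,q]$.

We have $\mathsf s(0)-\mathsf s(\frac12)<0.131$ and $\lambda\ge1$. So if $m\le q^{-2}$, and either $\lambda\ge2$ or $h=q$, then $\Phi(\frac12)-\Phi(m)\ge0.05$. By Lemma 11 this is incompatible with (H). In particular $m>q^{-2}$ at $h=q$.

If the claim failed, continuity would give $h\in[h_0,q]$ with $m=q^{-2}$. By Proposition 7, (H) holds at this $h$. We have just excluded this for $\lambda\ge2$. For $\lambda\le2$, Proposition 10 gives $f(\lambda)\ge-Cq^{-3/2}$. But the assumption on $\beta$ gives
$$f(\lambda)\le-\tfrac12C_0d^{-3/2}+Cq^{-2},$$
which is a contradiction if $C_0$ is large. Since $h_0$ was arbitrary, $m^*\ge q^{-2}$.

Finally, (3.5) and (3.3) give
$$\partial_hm=\sum_x\int_0^\beta\big(G(o,(x,t))-m^2\big)\,dt\le\chi(0)=\frac mh.$$
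So $m/h$ is nonincreasing, and $\ell_L=\lim_{h\downarrow0}m/(\beta h)\ge q^{-2}/(\beta h_0)$ for large $L$. Hence $\ell_L\to\infty$. ∎

*Proof of Proposition 3.* This model represents $-\sum_{\{x,y\}}(uT+(1-u)Q)$ on copies of $\mathbb C^3$, where now $Q=\sum_{a,b}|aa\rangle\langle bb|$ [18]. Inserting a link multiplies the weight by $\frac13$ if it joins different loops, and by at most $3$ otherwise. Thus $\langle uT+(1-u)Q\rangle\le\frac13+3\kappa(e)$. The entropy per site is at most $\log3$. Comparison with the product state whose one-site matrix is $\operatorname{diag}(\frac23,\frac16,\frac16)$ gives
$$\lambda\big(\tfrac13+3\kappa(e)\big)+\log3\ge\tfrac\lambda2+\log3-\tfrac13\log2.$$
Since $\lambda\ge1.4>2\log2$, we get $\kappa(e)\ge c$.

The infrared bound of [18] and the proof of (3.4) apply to this model, so $\hat\kappa$ satisfies (3.12). By Cauchy–Schwarz, the modes $k\ne0$ contribute $O(d^{-1/2})$ to $\kappa(e)=|\Lambda|^{-1}\sum_k\hat\kappa(k)\hat D(k)$ when $L$ is large. Hence $|\Lambda|^{-1}\hat\kappa(0)\ge c/2$. ∎

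### 3.4 Absence of long loops

*Proof of Theorem 1, part 2.* Fix $L\ge4d^2$ and $\vartheta\in(0,q^{-4}]$. Let $\beta$ vary in $(0,\beta_*-C_0d^{-5/2}]$, with $h=\vartheta/\beta$.

Suppose that $m\le q^2\vartheta$ at some such $\beta$. Then $m\le q^{-2}$. Moreover, (3.4) with $t=\beta$ gives $\sum_x\tau(x)\le q^2+C$, so (H) holds and Proposition 10 applies. Since
$$f(\lambda)\ge\tfrac12C_0d^{-3/2}-Cq^{-2},$$
we conclude that $m\le d^{3/2}\vartheta$ if $C_0$ is large.

Thus $m$ takes no value in $(d^{3/2}\vartheta,\,q^2\vartheta]$. It is continuous in $\beta$ and tends to $\tanh\vartheta$ as $\beta\downarrow0$. Therefore $m\le d^{3/2}\beta h$ on the whole interval. Letting $h\downarrow0$ gives $m^*=0$ and $\ell_L\le d^{3/2}$. ∎

*Proof of Theorem 2.* Suppose first that $m^*>q^{-2}$ or $\beta\ge\beta_*+C_0d^{-5/2}$. Then $\lambda\ge\frac12$ by part 2 of Theorem 1. For each $h\in(0,q]$ we have $m\ge q^{-2}$ for large $L$, by monotonicity in the first case and by Section 3.3 in the second. Apply Proposition 7 and Lemma 11, let $L\to\infty$, and then let $h\downarrow0$. It follows that $m^*$ maximises $x^2/2+\mathsf s(x)/\lambda$ on $[0,1]$ up to an error of $\frac32d^{-1/24}$.

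This function is jointly continuous in $(x,1/\lambda)\in[0,1]\times[0,2]$. Its unique maximiser is $\mu(\lambda)$, with $\mu(\infty)=1$. By compactness, $m^*-\mu(\lambda)\to0$ uniformly.

In the remaining case $m^*\le q^{-2}$ and $\lambda\le1+O(1/d)$, so both $m^*$ and $\mu(\lambda)$ tend to zero uniformly. ∎
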